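\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\RO}{\mathrm{O}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
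\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fc}{\mathfrak{c}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\tp}{{}^{t}}

\begin{document}

\title{Root Numbers of Symplectic Cusp Forms on $\GL_{2n}$\\ in the Conductor Aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We count the self-dual cohomological cuspidal representations of $\GL_{2n}$ over a totally real field with given weight and conductor. We prove that their root numbers equidistribute as the conductor grows, uniformly in the weight and with a square-root saving. For symplectic representations this solves a problem raised by Dalal and Gerbelli-Gauthier. Over $\BQ$ and for $n\geqslant 2$ we also find the main term of the discrepancy: the sign $+1$ is strictly more frequent for every large conductor. The proofs do not use the endoscopic classification.
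\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a totally real number field with ring of ad\`eles $\BA$. The standard $L$-function of a self-dual cuspidal automorphic representation $\pi$ of $\GL_N(\BA)$ satisfies a functional equation with sign
$$w(\pi):=\varepsilon(1/2,\pi)\in\{\pm1\}.$$
This {\it root number} is $1$ when $\pi$ is of orthogonal type \cite{Lap}. For $\pi$ of symplectic type both values occur, and their proportions in a family are among the invariants needed to predict the distribution of its low-lying zeros \cite{SST}. The most basic families are obtained by fixing the infinitesimal character and letting the conductor grow. One expects the two signs to be equally likely in them.

For classical newforms this was proved by Iwaniec, Luo and Sarnak \cite{ILS} in squarefree level and by K.~Martin \cite{Ma2} in general. Martin also showed that the signs are biased towards $+1$ (\cite{Ma1}, \cite{Ma2}). Similar biases were obtained by Luo, Pi and Wu \cite{LPW} for certain Hilbert newforms of cubic level, and by Ibukiyama \cite{Ibu} for paramodular forms of degree two and prime level.

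In arbitrary rank, Dalal and Gerbelli-Gauthier \cite{DGG} treated the weight aspect. Assuming the endoscopic classification, they determined the fixed conductors for which the root numbers equidistribute as the infinitesimal character tends to infinity. They left the conductor aspect open (\cite{DGG} \S 1.2.4). One difficulty is that the size of the family is itself unknown: the test function with which they count it comes from an abstract Paley--Wiener theorem. The level aspect of the twisted trace formula has been studied by Takanashi and Wakatsuki \cite{TW}, for principal congruence subgroups and with a Steinberg or supercuspidal component at an auxiliary place. This does not isolate the conductor. In this paper we settle the conductor aspect for symplectic representations, in every rank and for all conductors.

\subsection{Main results}

Let $d=[F:\BQ]$, $n\geqslant1$ and $N=2n$. A {\it weight} is a family $\lambda=(\lambda_v)_{v\mid\infty}$ of sequences of integers $\lambda_{v,1}\geqslant\dots\geqslant\lambda_{v,n}\geqslant0$. We set $a_{v,i}:=\lambda_{v,i}+n-i+\frac12$, and we write $\dim(\lambda)$ for the dimension of the irreducible representation of $\SO_{2n+1}(\BC)^d$ with highest weight $\lambda$.

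For a nonzero integral ideal $\Fn$, of norm $|\Fn|$, let $\CF(\lambda,\Fn)$ be the set of self-dual cuspidal automorphic representations of $\GL_{2n}(\BA)$ with conductor exactly $\Fn$ and with infinitesimal character $\{\pm a_{v,1},\dots,\pm a_{v,n}\}$ at each $v\mid\infty$. These representations are of symplectic type (see \S\ref{representations}), and every cohomological cuspidal representation of symplectic type lies in one of these sets. Put
$$\Delta(\lambda,\Fn):=\sum_{\pi\in\CF(\lambda,\Fn)}w(\pi).$$
Define a multiplicative function $\varphi_n$ and two constants by
$$\sum_{\Fn}\frac{\varphi_n(\Fn)}{|\Fn|^s}=\frac{\zeta_F(s-n)}{\zeta_F(s)\zeta_F(2s)^n},\qquad c_{F,n}:=2^{1-nd}\prod_{j=1}^n|\zeta_F(1-2j)|,\qquad \beta:=\max\left(n-1,\tfrac12\right).$$
Throughout the paper $\epsilon>0$ is arbitrary, and implied constants depend only on $F$, $n$ and $\epsilon$.

\begin{thm}\label{main 1}
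For all $\lambda$ and $\Fn$ we have $|\Fn|^{n-\epsilon}\ll\varphi_n(\Fn)\ll|\Fn|^{n+\epsilon}$ and
$$\#\CF(\lambda,\Fn)=c_{F,n}\dim(\lambda)\varphi_n(\Fn)+O\left(\dim(\lambda)|\Fn|^{\beta+\epsilon}\right).$$
\end{thm}

\begin{thm}\label{main 2}
For all $\lambda$ and $\Fn$ we have $|\Delta(\lambda,\Fn)|\ll\dim(\lambda)|\Fn|^{n-1/2+\epsilon}$. Consequently, as $|\Fn|\to\infty$ and uniformly in $\lambda$,
$$\frac{\#\{\pi\in\CF(\lambda,\Fn)\mid w(\pi)=1\}}{\#\CF(\lambda,\Fn)}=\frac12+O\left(|\Fn|^{-1/2+\epsilon}\right).$$
\end{thm}

For $n=1$ and $F=\BQ$, the main term of Theorem \ref{main 1} is that of the dimension formula for newforms \cite{GMa}. Summing over $\Fn$ gives the following.

\begin{cor}
For each sign, the number of $\pi\in\bigcup_{|\Fn|\leqslant X}\CF(\lambda,\Fn)$ with that root number is asymptotic, as $X\to\infty$, to
$$\frac{c_{F,n}\dim(\lambda)\operatorname{Res}_{s=1}\zeta_F(s)}{2(n+1)\zeta_F(n+1)\zeta_F(2n+2)^n}\,X^{n+1}.$$
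\end{cor}

Our last result shows that the exponent in Theorem \ref{main 2} is optimal and that Martin's bias persists in all ranks. For $m\geqslant1$ set
$$M(m):=\sum_\Lambda\chi(\RO(\Lambda)).$$
Here $\chi$ is the rational Euler characteristic, and $\Lambda$ runs over the isometry classes of integral symmetric bilinear $\BZ$-lattices of rank $2n$, of any signature, whose discriminant group is cyclic of order $m$. Write $\zeta(s)^{-n}=\sum_{e\geqslant 1}\mu_n(e)e^{-s}$.

\begin{thm}\label{main 3}
Let $F=\BQ$ and $n\geqslant2$, and put $\gamma(\lambda):=\dim(\lambda)\prod_{i=1}^n(n-i+\frac12)/a_i$. Then
$$\Delta(\lambda,m)=2^{1-n}\gamma(\lambda)\sum_{e^2\mid m}\mu_n(e)M(m/e^2)+O\left(\dim(\lambda)m^{n-1+\epsilon}\right).$$
The sum over $e$ is positive and $\gg m^{n-1/2-\epsilon}$. In particular, for each $\lambda$ we have $\Delta(\lambda,m)>0$ for all sufficiently large $m$.
\end{thm}

\begin{rmk}
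These results are unconditional. The paper \cite{DGG} also considers conjugate self-dual representations and averages weighted by Hecke eigenvalues, which are not treated here.
\end{rmk}

\subsection{Plan of the paper and comments on the proofs}

Section \ref{preliminaries} collects notation and known results. In Section \ref{Lefschetz} we introduce two involutions on the cohomology of $\PGL_N$, both built from $g\mapsto\tp g^{-1}$. We state a spectral and a geometric expansion for their Lefschetz numbers and deduce Theorems \ref{main 1} and \ref{main 2}. The use of such Lefschetz numbers to detect cusp forms is classical, see \cite{RS}, \cite{BLS} and \cite{CC}.

One of the involutions is the Fricke involution of level $\Fn$, which is used in \cite{DGG}. It comes from the functional equation for $\GL_N\times\GL_{N-1}$ and acts on a local newform by $w(\pi_v)^{N-1}=w(\pi_v)$. The main new ingredient is the other one, which comes from the functional equation for $\GL_N\times\GL_N$ and acts on a newform by $w(\pi_v)^N=1$. It is defined on cohomology of {\it level one}, with coefficients in the functions on $(\CO/\Fn)^N$, on which it acts by Fourier transform. Its fixed points therefore do not depend on $\Fn$, and the conductor only enters through quadratic Gauss sums.

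The spectral expansions are proved in Section \ref{spectral} and the geometric ones in Section \ref{geometric}. Theorem \ref{main 3} is proved in Section \ref{bias}. Appendix \ref{appendix} contains an estimate for masses of quadratic forms.

\section{Preliminaries}\label{preliminaries}

\subsection{Groups, forms, notations}\label{groups}

Let $\CO$ be the ring of integers of $F$, $\widehat\CO$ its profinite completion and $\BA_f$ the ring of finite ad\`eles. At a finite place $v$ we write $\Fp$, $\varpi$ and $q$ for the maximal ideal, a uniformizer and the size of the residue field. We fix a character $\psi$ of $F_v$ of conductor $\CO_v$. Vectors are rows, and $e_N=(0,\dots,0,1)$. The subgroup $K_0(\Fp^k)$, resp.\ $K_1(\Fp^k)$, of $\GL_N(\CO_v)$ consists of the matrices whose last row is congruent modulo $\Fp^k$ to a multiple of $e_N$, resp.\ to $e_N$. We use the same notation in other ranks, for the ad\`elic versions, and for the images in $\PGL_N$. In a representation with trivial central character the two groups have the same fixed vectors.

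For an arithmetic group $\Gamma$, $\chi(\Gamma)\in\BQ$ is its Euler characteristic, so that $\chi(\Gamma')=[\Gamma:\Gamma']\chi(\Gamma)$ for $\Gamma'$ of finite index. By Harder's Gauss--Bonnet formula \cite{Har}, if $\Gamma$ is arithmetic in a semisimple group then $\chi(\Gamma)$ is its covolume for the Euler--Poincar\'e measure. Moreover
\begin{equation}\label{Harder}
\chi(\Sp_{2n}(\CO))=\prod_{j=1}^n\zeta_F(1-2j).
\end{equation}

Set $G:=\PGL_N$, $\theta(g):=\tp g^{-1}$ and $G^+:=G\rtimes\langle\theta\rangle$. Let $w_0$ be the antidiagonal permutation matrix, $\eta:=\diag(-1,1,\dots,-1,1)$ and $J:=w_0\eta$. The matrix $J$ is alternating, and $J\theta$ acts on $G$ by the involution preserving the standard pinning.

An element $\delta=b\theta$ of $G(F)\theta$ defines a bilinear form $B(u,u')=u\,b\,\tp u'$ on $F^N$, up to a scalar. Since $x^{-1}\delta x=(x^{-1}b\,\tp x^{-1})\theta$, conjugation corresponds to change of basis. The matrix $A:=\tp b\,b^{-1}$ satisfies $B(uA,u')=B(u',u)$. It is thus an isometry of $B$, and its image in $G(F)$ is $\delta^{-2}$.

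Assume that $\delta$ has finite order. Then some power of $A$ is a scalar isometry, hence $\pm1$. So $A^h=1$ for an integer $h\geqslant 1$ depending only on $F$ and $N$. The kernel and the image of $A\mp1$ are complementary and orthogonal on both sides. Hence $B$ is nondegenerate and symmetric on $\ker(A-1)$, and nondegenerate and alternating on $\ker(A+1)=\ker(b+\tp b)$. The eigenvalues of $A$ other than $\pm1$ come in inverse pairs, and $N$ is even. It follows that
\begin{equation}\label{even}
\dim\ker(A+1)\ \mbox{ and }\ \dim\ker(A-1)\ \mbox{ are even.}
\end{equation}

\subsection{Representations}\label{representations}

Let $\pi\in\CF(\lambda,\Fn)$. It is unitary and regular algebraic. By Clozel's purity lemma (\cite{Clo} Lemme 4.9), for $v\mid\infty$ we have
\begin{equation}\label{piinfty}
\pi_v\simeq\mathcal D_{k_1}\times\dots\times\mathcal D_{k_n},\qquad k_i=2a_{v,i}+1.
\end{equation}
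Here $\mathcal D_k$ is the discrete series of $\PGL_2(\BR)$ of lowest weight $k$, and $\times$ denotes normalized parabolic induction. As $\varepsilon(1/2,\mathcal D_k)=(-1)^{k/2}$, the product of the archimedean root numbers is
\begin{equation}\label{winfty}
w_\infty=(-1)^{|\lambda|+dn(n+1)/2},\qquad|\lambda|:=\sum_{v,i}\lambda_{v,i}.
\end{equation}

One of the partial $L$-functions $L^S(s,\pi,\Sym^2)$ and $L^S(s,\pi,\wedge^2)$ has a pole at $s=1$. In the first case $\pi$ would be the lift of a generic cuspidal representation of a quasi-split $\SO_{2n}$ \cite{GRS}, compatibly with the archimedean parameters \cite{CPSS}. This is impossible, because the parameter of \eqref{piinfty} is a sum of distinct irreducible symplectic representations and so is not orthogonal. Thus $\pi$ is of symplectic type, and its central character is trivial \cite{JS}. In particular the local root numbers $w(\pi_v)$ are signs which do not depend on the additive character.

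Now let $v$ be finite. If $\sigma$ is an irreducible generic representation of $\GL_r(F_v)$ with conductor exponent $c$, the theory of newforms and oldforms (\cite{JPSS1}, \cite{Jac}, \cite{Ree}) gives
\begin{equation}\label{oldforms}
\sum_{k\geqslant0}\dim\sigma^{K_1(\Fp^k)}\,T^k=\frac{T^c}{(1-T)^r}.
\end{equation}
Put $R_k:=\CO_v/\Fp^k$. The orbits of $\GL_r(\CO_v)$ on $R_k^r$ are those of the vectors $\varpi^{k-j}e_r$ for $0\leqslant j\leqslant k$, with stabilizers $K_1(\Fp^j)$. So for every smooth representation $\sigma$,
\begin{equation}\label{orbits}
(\sigma\otimes\BC[R_k^r])^{\GL_r(\CO_v)}\simeq\bigoplus_{j=0}^k\sigma^{K_1(\Fp^j)}.
\end{equation}

\begin{lem}\label{induced}
Formula \eqref{oldforms} also holds for $\sigma=\sigma_1\times\dots\times\sigma_s$, where the $\sigma_i$ are irreducible and generic and $c$ is the sum of their conductor exponents.
\end{lem}

\begin{proof}
It suffices to show that the series on the left of \eqref{oldforms} is multiplicative under induction. Let $\sigma=\sigma_1\times\sigma_2$, with $\sigma_i$ admissible, and let $P$ be the corresponding parabolic subgroup. By the Iwasawa decomposition, the left side of \eqref{orbits} is $(\sigma_1\otimes\sigma_2\otimes\BC[R_k^r])^{P(\CO_v)}$. An orbit of the unipotent radical on $R_k^r=R_k^{r_1}\times R_k^{r_2}$ is given by a vector $x_1$, together with a vector $x_2$ modulo the ideal $\Fp^{k-j}$ generated by the coordinates of $x_1$. Hence
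$$\sum_{j\leqslant k}\dim\sigma^{K_1(\Fp^j)}=\sum_{j\leqslant k}\dim\sigma_1^{K_1(\Fp^j)}\sum_{i\leqslant k-j}\dim\sigma_2^{K_1(\Fp^i)},$$
which is the required multiplicativity.
\end{proof}

\subsection{Twisted characters}

For $v\mid\infty$ let $V_v$ be the irreducible representation of $G(\BC)$ with highest weight $(\lambda_{v,1},\dots,\lambda_{v,n},-\lambda_{v,n},\dots,-\lambda_{v,1})$. Extend it to $G^+(\BC)$ by letting $J\theta$ fix a highest weight vector. Then $G^+(F)$ acts on $V_\lambda:=\bigotimes_vV_v$ through the real embeddings. Jantzen's formula (\cite{Jan}, see also \cite{KLP}) states that, for $t$ diagonal, $\Tr(tJ\theta\mid V_v)$ is the value at $(t_1/t_N,\dots,t_n/t_{n+1})$ of the irreducible character of $\SO_{2n+1}(\BC)$ with highest weight $\lambda_v$.

\begin{lem}\label{twisted characters}
Let $\delta=b\theta\in G(F)\theta$ have finite order. Then $|\Tr(\delta\mid V_\lambda)|\leqslant\dim(\lambda)$. If $b$ is alternating, the trace is $\dim(\lambda)$. If $b$ is symmetric and $F=\BQ$, it is $(-1)^{|\lambda|}\gamma(\lambda)$.
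\end{lem}

\begin{proof}
Being semisimple, $\delta$ is conjugate over $\BC$ to some $tJ\theta$. The ratios $t_i/t_{N+1-i}$ are then roots of unity, which gives the inequality. We may take these ratios all equal to $1$ if $b$ is alternating, and all equal to $-1$ if $b$ is symmetric. In the second case put $a_i^0=n-i+\frac12$. By Weyl's formula, the character at $(-e^{\sqrt{-1}x_j})_j$ equals $(-1)^{|\lambda|}\det(\cos a_ix_j)/\det(\cos a^0_ix_j)$. As $x\to0$ this tends to
$$(-1)^{|\lambda|}\prod_{i<j}\frac{a_i^2-a_j^2}{(a_i^0)^2-(a_j^0)^2}=(-1)^{|\lambda|}\gamma(\lambda).\qedhere$$
\end{proof}

\section{A Lefschetz formula for self-dual representations}\label{Lefschetz}

\subsection{The fixed point formula}

Let $K_\infty=\prod_{v\mid\infty}\mathrm{PO}(N)$ and $X_\infty=G(F\otimes\BR)/K_\infty$. The space
$$H^*:=\varinjlim_KH^*\left(G(F)\backslash X_\infty\times G(\BA_f)/K,\ V_\lambda\right)$$
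is an admissible representation of $\mathbf G:=G(\BA_f)\rtimes\langle\theta\rangle$. Let $K^+$ be a compact open subgroup of $\mathbf G$ not contained in $G(\BA_f)$, put $K=K^+\cap G(\BA_f)$, and let $\rho$ be a smooth finite-dimensional representation of $K^+$. For any $\kappa\in K^+\setminus K$ set
$$\Lef(K^+,\rho):=\sum_i(-1)^i\Tr\left(\kappa\mid(H^i\otimes\rho)^K\right).$$
A {\it fixed pair} for $K^+$ is a pair $(xK,\delta)$, where $x\in G(\BA_f)$, the element $\delta\in G(F)\theta$ has finite order, and $x^{-1}\delta x\in K^+$. The group $G(F)$ acts on fixed pairs, and we write $\Gamma_{x,\delta}$ for the stabilizer of $(xK,\delta)$.

\begin{prop}\label{fixed point}
There are finitely many $G(F)$-orbits of fixed pairs. Summing over them, we have
$$\Lef(K^+,\rho)=\sum_{(xK,\delta)}\chi(\Gamma_{x,\delta})\Tr(\delta\mid V_\lambda)\Tr\rho(x^{-1}\delta x).$$
\end{prop}

\begin{proof}
We use Brown's formula (\cite{Bro}, see also \cite{Hor}). An arithmetic group $\Gamma$ has finitely many conjugacy classes of elements $\gamma$ of finite order, and for every finite-dimensional complex representation $E$,
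$$\sum_i(-1)^i\dim H^i(\Gamma,E)=\sum_{(\gamma)}\chi(Z_\Gamma(\gamma))\Tr(\gamma\mid E).$$
Put $\Gamma_x^+=G^+(F)\cap xK^+x^{-1}$ and $\rho^x(\gamma)=\rho(x^{-1}\gamma x)$. Since $G(F)\backslash X_\infty\times G(\BA_f)=G^+(F)\backslash X_\infty\times\mathbf G$ and $X_\infty$ is contractible,
$$(H^*\otimes\rho)^{K^+}=\bigoplus_{x\in G^+(F)\backslash\mathbf G/K^+}H^*(\Gamma_x^+,V_\lambda\otimes\rho^x).$$
The number $\Lef(K^+,\rho)$ is the Euler characteristic of this space minus that of the analogous space for $\rho\otimes\mathrm{sgn}$, where $\mathrm{sgn}$ is the nontrivial character of $K^+/K$. By Brown's formula it is the sum of $2\chi(Z_{\Gamma_x^+}(\delta))\Tr(\delta\mid V_\lambda\otimes\rho^x)$ over the $G^+(F)$-orbits of fixed pairs, where we identify $\mathbf G/K^+$ with $G(\BA_f)/K$. The element $\delta$ stabilizes $(xK,\delta)$. So these orbits are the $G(F)$-orbits, and $\Gamma_{x,\delta}$ has index two in $Z_{\Gamma_x^+}(\delta)$.
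\end{proof}

\subsection{The Fourier and Fricke involutions}

Let $v$ be finite and $k\geqslant0$. Let $\rho_k$ be the space of functions on $R_k^N$ that are invariant under scaling by $\CO_v^\times$. The formulas
$$(gf)(y)=f(yg),\qquad(\theta f)(y)=q^{-kN/2}\sum_{x\in R_k^N}f(x)\psi(\varpi^{-k}x\,\tp y)$$
make $\rho_k$ a representation of $G(\CO_v)\rtimes\langle\theta\rangle$. Indeed $\theta(gf)=\theta(g)(\theta f)$, and $\theta^2f=f$ because $f$ is even. For $\Fn=\prod\Fp_v^{k_v}$ we put $\rho_\Fn=\bigotimes_v\rho_{k_v}$ and
$$I(\Fn):=\Lef\left(G(\widehat\CO)\rtimes\langle\theta\rangle,\ \rho_\Fn\right).$$

Next let $t_k=\diag(1,\dots,1,\varpi^k)$. Then $t_k\theta$ is an involution normalizing $K_0(\Fp^k)$. We put $t_\Fn=(t_{k_v})_v$ and
$$I'(\Fn):=\Lef\left(K_0(\Fn)\rtimes\langle t_\Fn\theta\rangle,\ \mathbf 1\right).$$
Finally, define multiplicative functions $\alpha$ and $\alpha'$ on ideals by
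$$\sum_{m\geqslant0}\alpha(\Fp^m)T^m=\frac1{(1-T)(1-T^2)^n},\qquad\sum_{m\geqslant0}\alpha'(\Fp^m)T^m=\frac1{(1-T^2)^n}.$$

\begin{thm}\label{expansions}
\begin{enumerate}[(i)]
\item (Spectral side.) There is a number $\ell=\pm2^{(n-1)d}$, independent of $\Fn$, such that
\begin{align*}
I(\Fn)&=\ell\sum_{\Fc\mid\Fn}\alpha(\Fn/\Fc)\,\#\CF(\lambda,\Fc)+O\left(\dim(\lambda)|\Fn|^{\beta+\epsilon}\right),\\
I'(\Fn)&=\ell\,w_\infty\sum_{\Fc\mid\Fn}\alpha'(\Fn/\Fc)\,\Delta(\lambda,\Fc)+O\left(\dim(\lambda)|\Fn|^{\beta+\epsilon}\right).
\end{align*}
\item (Geometric side.) We have $|I'(\Fn)|\ll\dim(\lambda)|\Fn|^{n-1/2+\epsilon}$ and
$$I(\Fn)=2^{1-d}\prod_{j=1}^n\zeta_F(1-2j)\cdot\dim(\lambda)|\Fn|^n+O\left(\dim(\lambda)|\Fn|^{n-1}\right).$$
\end{enumerate}
\end{thm}

\subsection{The counting formula and equidistribution}\label{deduction}

We show that Theorem \ref{expansions}, for a given $n$, implies Theorems \ref{main 1} and \ref{main 2} for the same $n$.

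Since $\alpha\geqslant0$, comparing the two expansions of $I(\Fn)$ for large $|\Fn|$ gives
\begin{equation}\label{sign}
\mathrm{sign}(\ell)=\mathrm{sign}\prod_{j=1}^n\zeta_F(1-2j)=(-1)^{dn(n+1)/2}.
\end{equation}
Therefore
\begin{align*}
\sum_{\Fc\mid\Fn}\alpha(\Fn/\Fc)\,\#\CF(\lambda,\Fc)&=c_{F,n}\dim(\lambda)|\Fn|^n+O\left(\dim(\lambda)|\Fn|^{\beta+\epsilon}\right),\\
\sum_{\Fc\mid\Fn}\alpha'(\Fn/\Fc)\,\Delta(\lambda,\Fc)&=O\left(\dim(\lambda)|\Fn|^{n-1/2+\epsilon}\right).
\end{align*}
The Dirichlet inverses of $\alpha$ and $\alpha'$ are the coefficients of $\zeta_F(s)^{-1}\zeta_F(2s)^{-n}$ and $\zeta_F(2s)^{-n}$. Their values at $\Fm$ are $O(|\Fm|^\epsilon)$. Inversion now gives the formula for $\#\CF(\lambda,\Fn)$ and the bound for $\Delta(\lambda,\Fn)$.

It remains to estimate $\varphi_n$. The number $q^{-nk}\varphi_n(\Fp^k)$ is the truncation in degree $k$ of the polynomial $(1-x)(1-x^2)^n$, evaluated at $x=q^{-n}\leqslant2^{-n}$. It differs from $1$ by at most $(1+x)(1+x^2)^n-1\leqslant\frac32\cdot\frac54-1=\frac78$. Hence $|\Fn|^{-\epsilon}\ll\varphi_n(\Fn)|\Fn|^{-n}\ll|\Fn|^\epsilon$. This completes the deduction.

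\section{The spectral side}\label{spectral}

We prove Theorem \ref{expansions}(i) by induction on $n$. The proof of part (ii) in Section \ref{geometric} is independent of this section. So by \S\ref{deduction} we may assume Theorem \ref{main 1} in all ranks smaller than $n$.

Let $\sigma$ be an irreducible generic self-dual representation of $G(F_v)$, realized in its Whittaker model. The formula
$$(\theta W)(g)=W(J\theta(g))$$
defines an involution which extends $\sigma$ to $G^+(F_v)$. It fixes the spherical vector if there is one. It does not depend on the additive character, since $J\theta$ centralizes $\diag(a^{N-1},\dots,a,1)$ in $G$. If $\pi\in\CF(\lambda,\Fc)$, then $\phi\mapsto\phi\circ\theta$ preserves the space of $\pi$ by multiplicity one. The global Whittaker function of $\phi\circ\theta$ is $g\mapsto W_\phi(J\theta(g))$. So this involution is the tensor product of the local ones.

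\subsection{The finite places}

Part (ii) of the next proposition is due to Dalal and Gerbelli-Gauthier \cite{DGG}. We prove both parts together. The idea of encoding vectors by symmetric polynomials comes from \cite{JPSS1} and \cite{Ree}.

\begin{prop}\label{local}
Let $v$ be finite, let $\sigma$ be as above, and let $c$ be its conductor exponent. The spaces $(\sigma\otimes\rho_k)^{G(\CO_v)}$ and $\sigma^{K_0(\Fp^k)}$ vanish for $k<c$. If $m=k-c\geqslant0$, then:
\begin{enumerate}[(i)]
\item the trace of $\theta$ on $(\sigma\otimes\rho_k)^{G(\CO_v)}$ is $\alpha(\Fp^m)$;
\item the trace of $t_k\theta$ on $\sigma^{K_0(\Fp^k)}$ is $w(\sigma)\alpha'(\Fp^m)$.
\end{enumerate}
\end{prop}

\begin{proof}
Call the two spaces $E_N$ and $E_{N-1}$, and write $u\mapsto u'$ for the involution on each. Let $r\in\{N,N-1\}$. By \eqref{oldforms} and \eqref{orbits}, $E_r$ vanishes for $k<c$ and has dimension $\binom{m+r}{r}$ otherwise.

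We attach to $u\in E_r$ a function $h_u$ on $\GL_r(F_v)$. If $r=N-1$, let $h_u(g)=u(\diag(g,1))$. If $r=N$, write $u=\sum_jW_j\otimes f_j$, view each $f_j$ as a function on $F_v^N$ supported on $\CO_v^N$, and let
$$h_u(g)=|\det g|^{1/2}\sum_jW_j(g)f_j(e_Ng).$$
In both cases $h_u$ is right invariant under $\GL_r(\CO_v)$ and transforms on the left like a Whittaker function. So it is determined by its values at the diagonal matrices $\varpi^\mu$, $\mu\in\BZ^r$, and these vanish unless $\mu_1\geqslant\dots\geqslant\mu_r\geqslant0$.

An element of the Whittaker model of $\sigma$ that vanishes on the mirabolic subgroup is zero \cite{BZ}. Hence $u\mapsto h_u$ is injective. This is immediate for $r=N-1$. For $r=N$, the vanishing of $h_u$ gives $\sum_jf_j(x)W_j=0$ for all $x\neq0$, and then also for $x=0$ by local constancy.

Let $s_\mu$ be the Schur polynomial in $X=(X_1,\dots,X_r)$ and $\delta_r$ the modular character of the Borel subgroup of $\GL_r$. Let $Q$ be the polynomial such that $L(s,\sigma)^{-1}=Q(q^{1/2-s})$. Define symmetric formal power series
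$$Z_u(X)=\sum_\mu h_u(\varpi^\mu)\delta_r(\varpi^\mu)^{-1/2}s_\mu(X),\qquad P_u(X)=Z_u(X)\prod_{i=1}^rQ(X_i).$$
The map $u\mapsto P_u$ is injective.

Give the $X_i$ complex values of modulus one, and let $\tau$ be the irreducible unramified principal series of $\GL_r(F_v)$ with these Satake parameters. Put $Y=q^{1/2-s}X$ and $y=Y_1\cdots Y_r$. By Shintani's formula \cite{Shi}, $Z_u(Y)$ is, for $\mathrm{Re}(s)$ large, the Rankin--Selberg integral $\Psi(s)$ of $u$ against the spherical Whittaker function of $\tau$. By \cite{JPSS2}, the quotient $\Psi(s)/L(s,\sigma\times\tau)=P_u(Y)$ is a Laurent polynomial in $q^{-s}$, and
$$\frac{\widetilde\Psi(1-s)}{L(1-s,\sigma\times\tau^\vee)}=\varepsilon(s,\sigma\times\tau,\psi)\frac{\Psi(s)}{L(s,\sigma\times\tau)},\qquad\varepsilon(s,\sigma\times\tau,\psi)=w(\sigma)^ry^c.$$
Here $\widetilde\Psi$ is obtained by replacing each Whittaker function $W(g)$ by $W(w_0\theta(g))$, and each $f_j$ by its Fourier transform $\widehat f_j$.

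For $W$ in the model of $\sigma$ we have $W(w_0\theta(g))=(\theta W)(\eta g)$. We also have
$$\widehat f_j(x)=q^{-kN/2}(\theta f_j)(\varpi^kx),\qquad\diag(\varpi^kg,1)\,t_k=\varpi^k\diag(g,1).$$
So in both cases $\widetilde\Psi$ is formed with the function $g\mapsto h_{u'}(\varpi^k\eta_rg)$ in place of $h_u$, where $\eta_r$ is the upper left block of $\eta$ of size $r$. The value of this function at $\varpi^\mu$ is $h_{u'}(\varpi^k\varpi^\mu)$. Hence $\widetilde\Psi(1-s)=y^kZ_{u'}(Y^{-1})$, and the functional equation reads
\begin{equation}\label{FE}
y^mP_{u'}(Y^{-1})=w(\sigma)^rP_u(Y).
\end{equation}

Comparing powers of $q^{-s}$, we see that the homogeneous parts of $P_u$ and $P_{u'}$ of degree $>rm$ vanish whenever all $|X_i|=1$. They are therefore zero. Then \eqref{FE} is an identity of Laurent polynomials, and it shows that $P_u$ has degree at most $m$ in each variable. The symmetric polynomials with this property form a space of dimension $\binom{m+r}{r}$. So $u\mapsto P_u$ is an isomorphism onto that space.

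This space has the basis of monomial symmetric functions, indexed by the sequences $m\geqslant\mu_1\geqslant\dots\geqslant\mu_r\geqslant0$. By \eqref{FE}, the involution is $w(\sigma)^r$ times the permutation $(\mu_i)\mapsto(m-\mu_{r+1-i})$ of this basis. For $r=2n$ the permutation has $\binom{n+\lfloor m/2\rfloor}{n}=\alpha(\Fp^m)$ fixed points. For $r=2n-1$ it has $\binom{n-1+m/2}{n-1}$ fixed points if $m$ is even and none if $m$ is odd, that is, $\alpha'(\Fp^m)$.
\end{proof}

\subsection{The archimedean places}

Computations like the following go back to \cite{RS}, see also \cite{CC} \S 2. We include a proof because we need the exact constant. Let $\Fg_v$ be the complexified Lie algebra of $G(F_v)$ and $\Fg=\bigoplus_{v\mid\infty}\Fg_v$.

\begin{lem}\label{archimedean}
Let $\pi_\infty$ be given by \eqref{piinfty}. The alternating trace $\ell$ of $\theta$ on $H^*(\Fg,K_\infty;\pi_\infty\otimes V_\lambda)$ equals $\pm2^{(n-1)d}$.
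\end{lem}

\begin{proof}
By the K\"unneth formula we may work at one place $v$. We compute the alternating trace on the complex $\Hom_{\RO(N)}(E^i,\pi_v)$, where $E^i=\wedge^i\mathfrak s\otimes V_v^\vee$ and $\mathfrak s$ is the space of traceless symmetric matrices. Note that $\theta$ acts by $-1$ on $\mathfrak s$ and commutes with $\RO(N)$.

Identify the characters of $T=\SO(2)^n$ with $\BZ^n$, with basis $(f_i)$, and let $\xi=(n,\dots,2,1)$. The weights of $T$ on $\mathfrak s$ are $\pm f_i\pm f_j$ ($i<j$), $\pm2f_i$, and $0$ with multiplicity $n-1$. Exactly $n^2$ of them are positive on $\xi$, and their sum is $(2n,\dots,4,2)$. On $V_v^\vee\simeq V_v$ the pairing with $\xi$ is maximal on a single weight line, of weight $2\lambda_v$. The sum of these two weights is $\mathbf k=(k_1,\dots,k_n)$. Hence every weight $\mathbf m\neq\mathbf k$ of $E^i$ satisfies $\langle\mathbf m,\xi\rangle<\langle\mathbf k,\xi\rangle$. The weight space $E^i[\mathbf k]$ has dimension $\binom{n-1}{i-n^2}$, and $\theta$ acts on it by $(-1)^i$ times a sign independent of $i$.

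The restriction of $\pi_v$ to $\RO(N)$ is induced from $\RO(2)^n$. By Frobenius reciprocity, an irreducible representation $\tau$ of $\RO(N)$ occurs in $\pi_v$ with multiplicity $\sum\dim\tau[\mathbf m]$, summed over $\mathbf m\in\mathbf k+2\BZ_{\geqslant0}^n$. If $\tau$ occurs in $E^i$, only $\mathbf m=\mathbf k$ can contribute. So the only type that $E^i$ and $\pi_v$ can share is the one of highest weight $\mathbf k$, which is unique since $k_n>0$. It occurs once in $\pi_v$, so $\theta$ acts on it there by a sign. Its isotypic part in $E^i$ is generated by $E^i[\mathbf k]$ and has multiplicity $\dim E^i[\mathbf k]$. The alternating trace is therefore $\pm\sum_i\binom{n-1}{i-n^2}=\pm2^{n-1}$.
\end{proof}

\subsection{The non-cuspidal contribution}

By \cite{Fra} Theorem 18, $H^*$ is the $(\Fg,K_\infty)$-cohomology of the space of automorphic forms with coefficients in $V_\lambda$. By \cite{FS} it decomposes along cuspidal supports:
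$$H^*=\bigoplus_\Phi H^*_\Phi.$$
Here $\Phi=\{\sigma_1,\dots,\sigma_s\}$ is a family of cuspidal automorphic representations of groups $\GL_{N_i}(\BA)$, not necessarily unitary, with $\sum N_i=N$. At each $v\mid\infty$ the union of their infinitesimal characters is $\{\pm a_{v,i}\}$. The involution $\theta$ maps $H^*_\Phi$ to $H^*_{\Phi^\vee}$. So only the self-dual $\Phi$ contribute to $I(\Fn)$ and $I'(\Fn)$.

If $\Phi=\{\pi\}$, then $H_\Phi^*=H^*(\Fg,K_\infty;\pi_\infty\otimes V_\lambda)\otimes\pi_f$. By Proposition \ref{local} and Lemma \ref{archimedean}, these summands give exactly the main terms in Theorem \ref{expansions}(i). By \eqref{orbits} we have $(H^*_\Phi\otimes\rho_\Fn)^{G(\widehat\CO)}\simeq\bigoplus_{\Fm\mid\Fn}(H_\Phi^*)^{K_0(\Fm)}$. The next proposition therefore completes the proof.

\begin{prop}
The sum of $\dim(H_\Phi^*)^{K_0(\Fn)}$ over all $\Phi=\Phi^\vee$ with $s\geqslant2$ is $O(\dim(\lambda)|\Fn|^{\beta+\epsilon})$.
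\end{prop}

\begin{proof}
We first bound a single term. By \cite{Fra} Theorem 14, the automorphic forms with cuspidal support $\Phi$ admit a finite filtration whose associated graded module is a direct summand of
$$\bigoplus_{(P,\Pi)}\Ind_P^G\left(\Pi\otimes\Sym(\Fa_P^*)\right).$$
Here $P$ is a standard parabolic subgroup, and $\Pi$ is a twist of a discrete automorphic representation of its Levi subgroup with cuspidal support $\Phi$. By \cite{MW}, such a pair is determined by an ordered partition of $\Phi$, so there are $O(1)$ pairs.

By Shapiro's lemma and Kostant's theorem, the cohomology of the term indexed by $(P,\Pi)$ is a sum of copies of $\Ind_P^G\Pi_f$. The number of copies is at most a sum, over a subset of the Weyl group, of dimensions of relative Lie algebra cohomology spaces of an irreducible unitary representation of the Levi subgroup, with irreducible coefficients. By \cite{VZ} Theorems 5.5 and 5.6 these dimensions are $O(1)$, independently of $\lambda$. Since $\Ind_P^G\Pi_f$ is a subquotient of $\sigma_{1,f}\times\dots\times\sigma_{s,f}$, Lemma \ref{induced} gives
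$$\dim(H_\Phi^*)^{K_0(\Fn)}\ll|\Fn|^\epsilon.$$
It also shows that this dimension is zero unless the product of the conductors of the $\sigma_i$ divides $\Fn$.

We now count the relevant $\Phi$. There are $O(1)$ choices for the $N_i$ and the infinitesimal characters, and $O(|\Fn|^\epsilon)$ choices for the conductors. Fix these data. Then $\Phi$ consists of self-dual members and of pairs $\{\sigma,\sigma^\vee\}$.

A self-dual member has symmetric infinitesimal character. So it lies in a family $\CF(\lambda',\Fc)$ for $\GL_{2n'}$ with $n'\leqslant n-1$. By the induction hypothesis there are $O(\dim(\lambda')|\Fc|^{n-1+\epsilon})$ choices for it.

Consider a pair $\{\sigma,\sigma^\vee\}$ on $\GL_r$, where $\sigma$ has conductor $\Fc$. Here $r\leqslant n$. The representation $\sigma\otimes|\det|^{r/2}$ is regular algebraic. So it occurs in the cuspidal cohomology of $\GL_r$ of level $K_1(\Fc)$, with coefficients in an algebraic representation $V'$ determined by its infinitesimal character (\cite{Clo} \S 3.5). By Shapiro's lemma, the full cohomology of this level is a sum of spaces $H^*(\Gamma,V'\otimes\BC[\GL_r(\widehat\CO)/K_1(\Fc)])$ over a fixed finite set of arithmetic groups $\Gamma$. For each $\Gamma$ the trivial module $\BC$ has a finite resolution by finitely generated projective modules. So the number of choices for $\sigma$ is $O(\dim(V')|\Fc|^r)$, and $|\Fc|^r\leqslant|\Fc^2|^{n/2}\leqslant|\Fc^2|^\beta$.

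Multiply these bounds. The conductors contribute $O(|\Fn|^{\beta+\epsilon})$. By Weyl's dimension formula, $\dim(\lambda)$ is a constant times
$$\prod_{v\mid\infty}\ \prod_ia_{v,i}\prod_{i<j}(a_{v,i}-a_{v,j})(a_{v,i}+a_{v,j}),$$
and every factor is at least $1/2$. Up to constants, the numbers $\dim(\lambda')$ and $\dim(V')$ are products over pairwise disjoint sets of these factors. Indeed, the infinitesimal characters of the members of $\Phi$ are disjoint, and in particular that of $\sigma$ contains no two opposite numbers. So the product of the dimensions is $O(\dim(\lambda))$.
\end{proof}

\section{The geometric side}\label{geometric}

In this section we prove Theorem \ref{expansions}(ii), starting from Proposition \ref{fixed point}.

\subsection{The Fourier involution}

The fixed pairs for $G(\widehat\CO)\rtimes\langle\theta\rangle$ form finitely many orbits, independent of $\lambda$ and $\Fn$. Let $(xK,\delta)$ be a fixed pair, with $\delta=b\theta$, and write $x^{-1}\delta x=b_0\theta$ with $b_0\in\GL_N(\widehat\CO)$. Averaging over scalars projects $\BC[R_k^N]$ onto $\rho_k$. So the trace of $b_{0,v}\theta$ on $\rho_k$ is the average over $z\in\CO_v^\times$ of the Gauss sums
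$$q^{-kn}\sum_{u\in R_k^N}\psi(z\varpi^{-k}\,u\,b_{0,v}\tp u).$$
If $b$ is alternating, each of these equals $q^{kn}$, and $\Tr\rho_\Fn(b_0\theta)=|\Fn|^n$.

In general, expanding the square shows that the squared modulus of such a sum is at most the number of $u\in R_k^N$ with $u(b_{0,v}+\tp b_{0,v})=0$. Taking the product over $v$, we get
$$|\Tr\rho_\Fn(b_0\theta)|^2\ll|\Fn|^{\dim\ker(b+\tp b)}.$$
If $b$ is not alternating, the exponent is at most $2n-2$ by \eqref{even}. By Lemma \ref{twisted characters} we obtain
$$I(\Fn)=\dim(\lambda)|\Fn|^n\sum_{b\ \mathrm{alternating}}\chi(\Gamma_{x,\delta})+O\left(\dim(\lambda)|\Fn|^{n-1}\right).$$

It remains to evaluate the sum. Every alternating $\delta$ is $G(F)$-conjugate to $J\theta$, whose centralizer is $C=\mathrm{PGSp}_{N}$. All unimodular alternating forms of rank $N$ over $\CO_v$ are equivalent, so $(xK,J\theta)$ is a fixed pair if and only if $x\in C(\BA_f)G(\widehat\CO)$. The sum thus runs over $C(F)\backslash C(\BA_f)/C(\widehat\CO)$. By strong approximation for $\Sp_N$, the similitude factor identifies this set with $\mathrm{Cl}_F/\mathrm{Cl}_F^2$, and it gives exact sequences
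$$1\to\Gamma_x^1/\{\pm1\}\to\Gamma_{x,J\theta}\to\{z\in F^\times\mid z\CO\mbox{ is the square of an ideal}\}/F^{\times2}\to1.$$
Here $\Gamma^1_x=\Sp_N(F)\cap x\Sp_N(\widehat\CO)x^{-1}$ has the same covolume as $\Sp_N(\CO)$. The group on the right has order $2^d\,\#(\mathrm{Cl}_F/\mathrm{Cl}_F^2)$. The sum is therefore $2^{1-d}\chi(\Sp_N(\CO))$. Together with \eqref{Harder} this proves the formula for $I(\Fn)$.

\subsection{The Fricke involution}\label{Fricke}

Let $(xK_0(\Fn),b\theta)$ be a fixed pair for $K_0(\Fn)\rtimes\langle t_\Fn\theta\rangle$, and lift $x$ and $b$ to $\GL_N$. Then $x^{-1}b\,\tp x^{-1}\in zK_0(\Fn)t_\Fn$ for some finite id\`ele $z$. After scaling $b$, we may assume that the ideal $\Fa$ generated by $z$ belongs to a fixed finite set of integral ideals. Put
$$\Lambda=F^N\cap\widehat\CO^Nx^{-1},\qquad\Lambda^\sharp=\{u\in F^N\mid B(u,\Lambda)\subset\Fa\},$$
with $B$ and $A$ as in \S\ref{groups}. The values of $B$ on $\Lambda$ generate $\Fa$.

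\begin{lem}\label{lattice}
We have $\Lambda^\sharp/\Lambda\simeq\CO/\Fn$ and $\Lambda^\sharp(A-1)\subset\Lambda$. The isometry class of $(\Lambda,B)$ determines the orbit of the fixed pair, and $|\chi(\Gamma_{x,\delta})|\leqslant2|\chi(\Aut(\Lambda,B))|$.
\end{lem}

\begin{proof}
Work at a finite place $v$, in the basis given by the rows of $x_v^{-1}$, and put $k=k_v$. The Gram matrix of $z_v^{-1}B$ is some $b_v\in K_0(\Fp^k)t_k$. Its last row and last column are divisible by $\varpi^k$, and
$$\Lambda_v^\sharp=\CO_v^Nb_v^{-1}=\CO_v^N+\Fp^{-k}e_N,\qquad\Lambda_vb_v=\CO_v^{N-1}\oplus\Fp^k.$$
The last row and column of $\tp b_v-b_v$ are also divisible by $\varpi^k$, and its last diagonal entry is zero. So for $u\in\Lambda_v^\sharp$ the vector $u(A-1)b_v=u(\tp b_v-b_v)$ lies in $\Lambda_vb_v$. This proves the first sentence.

The group $K_0(\Fp^k)$ is the stabilizer of the pair of lattices $(\Lambda_v,\Lambda_v^\sharp)$. So $(\Lambda,B)$ determines $xK_0(\Fn)$. Finally $\Aut(\Lambda,B)/\{\pm1\}$ is contained in $\Gamma_{x,\delta}$, with finite index because both are arithmetic subgroups of the centralizer of $\delta$.
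\end{proof}

The bound for $I'(\Fn)$ follows from Lemma \ref{twisted characters} and the next proposition.

\begin{prop}\label{Fricke bound}
Let $r\leqslant N$ be even. The sum of $|\chi(\Gamma_{x,\delta})|$ over the orbits of fixed pairs with $\dim\ker(A-1)=r$ is $O(|\Fn|^{\max(r-1,0)/2+\epsilon})$.
\end{prop}

\begin{proof}
In this proof ``bounded'' means bounded in terms of $F$ and $N$. Recall that $A^h=1$. The element $e=(1+A+\dots+A^{h-1})/h$ is the projector onto $\ker(A-1)$, and $h(1-e)\in(A-1)\BZ[A]$. Put $\Lambda_1=\Lambda\cap\mathrm{im}(e)$ and $\Lambda_2=\Lambda\cap\ker(e)$. These lattices are orthogonal. Since $A$ preserves $\Lambda$, we have $h\Lambda\subset\Lambda_1\oplus\Lambda_2\subset\Lambda$.

Suppose that $u\in\ker(e)$ and $B(u,\Lambda_2)\subset\Fa$. Then $hu\in\Lambda^\sharp$, and Lemma \ref{lattice} gives $h^2u=hu\cdot h(1-e)\in\Lambda_2$. So the discriminant of $\Lambda_2$ has bounded norm.

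Choose free sublattices $L_i\subset\Lambda_i$ of bounded index. Their Gram matrices $b_i$ are integral, and $b_1$ is symmetric of size $r$. The discriminant ideal of $\Lambda$ is $\Fa^N\Fn$, and a change of basis can multiply $\det b_i$ by the square of any unit. So we may arrange that $\det b_2$ lies in a fixed finite set, and that $\det b_1$ lies in a set of $O(1)$ elements $D$, depending only on $\Fn$, with $|N_{F/\BQ}D|\ll|\Fn|$.

There are $O(1)$ isometry classes of $L_2$. Indeed, $b_2\theta$ has order dividing $2h$ in $\GL_{N-r}\rtimes\langle\theta\rangle$, and such elements form finitely many geometric conjugacy classes, all closed. Those with a given determinant thus form finitely many closed $\SL_{N-r}$-orbits. The integral points of a closed orbit form finitely many $\SL_{N-r}(\CO)$-orbits, by \cite{BHC} Theorem 6.9.

A given $L=L_1\oplus L_2$ has $O(1)$ overlattices $\Lambda$ of bounded index. For each of them, $\Aut(L)\cap\Aut(\Lambda)$ has bounded index in both groups. Isometries commute with $A$, so $\Aut(L)=\Aut(L_1)\times\Aut(L_2)$. By Lemma \ref{lattice}, the sum in the statement is therefore
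$$\ll\sum_D\ \sum_{L_1:\ \det b_1=D}|\chi(\Aut(L_1))|.$$
This is $O(1)$ if $r=0$. If $r\geqslant2$ it is $O(|\Fn|^{(r-1)/2+\epsilon})$ by Proposition \ref{mass}(i).
\end{proof}

\section{The bias of root numbers}\label{bias}

In this section $F=\BQ$ and $n\geqslant2$, and we prove Theorem \ref{main 3}.

\subsection{The main term}

In \S\ref{Fricke} we may take $\Fa=\BZ$, and $B$ is then defined up to sign. A symmetric $\BZ_p$-lattice of rank $N$ has cyclic discriminant group of order $p^k$ if and only if its Gram matrix in some basis lies in $K_0(p^k)t_k$. Indeed, for $k\geqslant1$ such a lattice is the orthogonal sum of a unimodular lattice and a line. So the orbits of fixed pairs with $b$ symmetric correspond to the lattices $\Lambda$ in the definition of $M(m)$, up to changing the sign of the form.

The group $\Gamma_{x,\delta}$ consists of the automorphisms of $\Lambda$ preserving $B$ up to sign, modulo $\pm1$. Its Euler characteristic is $\chi(\RO(\Lambda))$ if $(\Lambda,B)\simeq(\Lambda,-B)$, and $2\chi(\RO(\Lambda))$ otherwise. So the sum of $\chi(\Gamma_{x,\delta})$ over the symmetric fixed pairs is $M(m)$.

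The other fixed pairs have $r\leqslant2n-2$ by \eqref{even}. Lemma \ref{twisted characters} and Proposition \ref{Fricke bound} give
$$I'(m)=(-1)^{|\lambda|}\gamma(\lambda)M(m)+O\left(\dim(\lambda)m^{n-3/2+\epsilon}\right).$$
By \eqref{winfty} and \eqref{sign} we have $\ell\,w_\infty=(-1)^{|\lambda|}2^{n-1}$. Comparing with Theorem \ref{expansions}(i) and inverting $\alpha'$, we obtain the formula of Theorem \ref{main 3}.

\subsection{Positivity}

If $a+b=2n$, the Euler--Poincar\'e measure of $\RO(a,b)$ is zero when $a$ and $b$ are odd. When they are even it has sign $(-1)^{ab/2}=1$. So all terms of $M(m)$ are nonnegative. Keeping only the genus of $\diag(1,\dots,1,m)$, Proposition \ref{mass}(ii) gives $M(m)\gg m^{n-1/2-\epsilon}$. The following lemma then finishes the proof of Theorem \ref{main 3}.

\begin{lem}
If $m$ has $\omega$ distinct prime factors, then $\sum_{e^2\mid m}\mu_n(e)M(m/e^2)\geqslant2^{-\omega}M(m)$.
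\end{lem}

\begin{proof}
We prove the inequality separately for the lattices in each rational quadratic space $U$. Say that an integral lattice in $U_p$ has {\it type} $k$ if its discriminant group is cyclic of order $p^k$. Fix a product Haar measure on $\RO(U)(\BA_f)$. Let $M_p(k)$ be the {\it mass} of the lattices of type $k$, that is, the sum of $\vol(\RO(\Lambda))^{-1}$ over their $\RO(U_p)$-orbits. Summing Harder's formula over each genus, we find that the contribution of $U$ to $M(m)$ is $c_U\prod_pM_p(v_p(m))$, where $c_U\geqslant0$ does not depend on $m$. It thus suffices to show that
$$\sum_{0\leqslant j\leqslant k/2}(-1)^j\binom njM_p(k-2j)\geqslant\frac12M_p(k).$$
We will prove that
\begin{equation}\label{growth}
M_p(k+2)\geqslant\tfrac12p^{N-1}M_p(k)\qquad(k\geqslant0).
\end{equation}
This is enough. Indeed $\frac12p^{N-1}\geqslant2n$, so each term of the alternating sum is at most half of the previous one in absolute value.

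A lattice of type $k+2$ has only one integral overlattice of index $p$. So $M_p(k+2)\geqslant\sum_\Lambda\nu(\Lambda)\vol(\RO(\Lambda))^{-1}$, where $\Lambda$ runs over the orbits of type $k$ and $\nu(\Lambda)$ is the number of its sublattices of index $p$ and type $k+2$. Every hyperplane of $\Lambda/p\Lambda$ on which $B$ is nondegenerate gives such a sublattice. To see this, lift the hyperplane to a unimodular lattice $\Lambda_0$ and write $\Lambda=\Lambda_0\perp\BZ_pu$. The sublattice is then $\Lambda_0\perp\BZ_ppu$.

If $k\geqslant1$, these hyperplanes are the $p^{N-1}$ complements of the radical. If $k=0$, they are the orthogonals of the non-isotropic lines. For $p$ odd there are $p^{N-1}\pm p^{n-1}\geqslant\frac12p^{N-1}$ of those. For $p=2$ and $\Lambda$ odd there are $2^{N-1}$. So \eqref{growth} follows once we know that, in $U_2$, the even unimodular lattices have mass at most that of the odd ones.

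For this we count Kneser neighbours, that is, pairs of unimodular lattices $\Lambda$ even and $\Lambda'$ odd whose intersection has index two in both. Given $\Lambda'$, the intersection must be its even sublattice, which has index $4$ in its dual. This leaves at most two choices for $\Lambda$. Given $\Lambda$, the quadratic form $B(u,u)/2$ on $\Lambda/2\Lambda$ is nondegenerate of dimension at least $4$, so it has at least five nonzero isotropic vectors. Each lifts to some $u\in\Lambda$ with $B(u,u)\equiv4\pmod 8$. The lattices
$$\Lambda'=\{y\in\Lambda\mid B(y,u)\in2\BZ_2\}+\BZ_2\,u/2$$
are then distinct odd neighbours of $\Lambda$. Computing the mass of the pairs in two ways, we find that the even mass is at most $2/5$ times the odd mass.
\end{proof}

\appendix

\section{Masses of quadratic forms of given determinant}\label{appendix}

The following consequence of Siegel's mass formula is in the spirit of the classical bounds for class numbers. We give a proof because we need it uniformly in the determinant and for all signatures. Implied constants may depend on $r$.

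\begin{prop}\label{mass}
Let $r\geqslant2$ be even and $D\in\CO\setminus\{0\}$. Let $Y$ be the variety of symmetric $r\times r$ matrices of determinant $D$.
\begin{enumerate}[(i)]
\item We have $\displaystyle\sum_{S\in\SL_r(\CO)\backslash Y(\CO)}|\chi(\SO_S(\CO))|\ll|N_{F/\BQ}D|^{(r-1)/2+\epsilon}$.
\item If $F=\BQ$, $r\geqslant4$ and $D>0$, the genus of $\diag(1,\dots,1,D)$ contributes $\gg D^{(r-1)/2-\epsilon}$ to this sum.
\end{enumerate}
\end{prop}

\begin{proof}
Assume first that $r\geqslant4$. Let $\omega_Y=dS/d(\det S)$, and fix a gauge form $\omega$ on $\SL_r$. For $S\in Y(F)$, the quotient $\omega_S=\omega/\omega_Y$ is a gauge form on $\SO_S$.

At a real place $v$ write $S=gS_0\tp g$ with $S_0=\diag(\pm1)$, so that $|\det g|^2=|D|_v$. The action of $g$ multiplies $|\omega_Y|$ by $|\det g|^{r-1}$, and conjugation by $g$ preserves $|\omega|$. Hence the Euler--Poincar\'e measure of $\SO_S(F_v)$ is $|D|_v^{(r-1)/2}|\omega_S|_v$ times a constant depending only on the signature. This constant is positive when $S$ is definite.

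Let $\Omega\subset Y(\widehat\CO)$ be open and stable under $\SL_r(\widehat\CO)$. By strong approximation, the $\SL_r(\CO)$-orbits in $\Omega\cap\SL_r(F)\cdot S$ correspond to the double cosets
$$\SO_S(F)\backslash\{g\in\SL_r(\BA_f)\mid g^{-1}\cdot S\in\Omega\}/\SL_r(\widehat\CO).$$
The Tamagawa number of $\SO_S$ is $2$ \cite{Wei}. Summing covolumes over these orbits $S'$, we get
\begin{equation}\label{Siegel}
\sum_{S'}|\chi(\SO_{S'}(\CO))|=c\,|N_{F/\BQ}D|^{(r-1)/2}\vol\left(\Omega\cap\SL_r(\BA_f)\cdot S,\ |\omega_Y|\right).
\end{equation}
Here $c$ depends only on $F$, $r$ and the signatures of $S$, and $c>0$ if $S$ is totally definite. By the Hasse--Minkowski theorem, an $\SL_r(\BA_f)$-orbit contains at most $(r+1)^d$ rational orbits. So the sum in (i) is
$$\ll|N_{F/\BQ}D|^{(r-1)/2}\prod_v\sigma_v,\qquad\sigma_v:=\vol(Y(\CO_v),|\omega_Y|_v).$$

If $v\nmid2D$, then $Y(\CO_v)$ is a single $\SL_r(\CO_v)$-orbit, and counting points modulo $\Fp$ gives $\sigma_v=1+O(q^{-2})$. For the other places, let $P_r(j)$ be the probability that a symmetric $r\times r$ matrix over $\CO_v$ has determinant in $\Fp^j$. The determinant is an affine function of the last diagonal entry, whose slope is the leading minor of size $r-1$. So $P_r(j)\leqslant\sum_{i=0}^jP_{r-1}(i)q^{i-j}$, and by induction $P_r(j)\leqslant(j+1)^{r-1}q^{-j}$. Now $\sigma_v$ is the density at $D$ of the distribution of the determinant. This density is constant on $D\CO_v^{\times2}$, a set of measure $\gg|D|_v$. Hence $\sigma_v\ll(v(D)+1)^{r-1}$ uniformly in $v$. It follows that $\prod_v\sigma_v\ll|N_{F/\BQ}D|^\epsilon$, which proves (i) for $r\geqslant 4$.

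For (ii), apply \eqref{Siegel} to $S=\diag(1,\dots,1,D)$ and $\Omega=\SL_r(\widehat\BZ)\cdot S$. For $p\nmid2D$ the volume of $\Omega_p$ is $\sigma_p$. For $p\mid2D$, the set $\Omega_p$ contains every point of $Y(\BZ_p)$ whose leading block of size $r-1$ is equivalent over $\BZ_p$ to the identity. This holds if the block is congruent to $1$ modulo $8$ when $p=2$, and if its determinant is the square of a unit when $p$ is odd. On this set the last diagonal entry is determined by the others, and $|\omega_Y|_p$ is the Haar measure in those other entries. So the volume of $\Omega_p$ is bounded below independently of $p$ and $D$. Thus $\vol(\Omega)\gg D^{-\epsilon}$.

Finally let $r=2$. Suppose that $-D$ is not a square, and let $\xi$ be the quadratic character attached to $F(\sqrt{-D})$. Then $\SO_S$ is an anisotropic torus with Tamagawa number $2$. The argument above applies once we insert the convergence factors $L_v(1,\xi)$. It replaces $\prod_v\sigma_v$ by $L(1,\xi)\prod_vL_v(1,\xi)^{-1}\sigma_v$. The factors with $v\nmid2D$ are now $1-q^{-2}$, and $L(1,\xi)\ll|N_{F/\BQ}D|^\epsilon$, so (i) holds.

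Suppose that $-D$ is a square. If $F\neq\BQ$, the groups $\SO_S(\CO)$ are infinite and abelian, so their Euler characteristics vanish. If $F=\BQ$, every class contains a matrix $\left(\begin{smallmatrix}0&a\\a&s\end{smallmatrix}\right)$ with $a^2=-D$ and $0\leqslant s<2|a|$. So there are at most $4|D|^{1/2}$ classes.
\end{proof}

\end{document}
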